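# Growth and saturation of the Taylor–Couette dynamo, uniformly in the resistivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unforced 3D MHD equations between two cylinders, with small resistivity $\varepsilon$ and any viscosity $\nu\ge\varepsilon^{1/3}$. We construct a smooth solution that leaves the Taylor–Couette flow at $t=-\infty$ and converges to a magnetised time-periodic wave as $t\to+\infty$. Its magnetic field grows at a rate comparable to $\varepsilon^{1/3}$ and then stays forever at size $\sqrt\nu\,\varepsilon^{1/(3p)}$ in $L^p$, for $1\le p\le\infty$. In particular, arbitrarily small seeds produce a permanent field whose amplitude does not degenerate as $\varepsilon\to0$. The wave is asymptotically stable within its symmetry class.

## 1. Introduction

Let $R_1<r<R_2$ and $\theta,z\in\mathbb R/2\pi\mathbb Z$, with $R_1>0$. The Taylor–Couette flow with the inner wall at rest is
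$$u_{TC}=r\Omega(r)\hat\theta+a_2\log(r/R_1)\hat z,\qquad \Omega=a_1(r^{-2}-R_1^{-2}),\qquad a_1a_2\ne0 .$$
We consider
$$
\begin{gathered}
\partial_tu+u\cdot\nabla u+\nabla P=\nu\Delta u+B\cdot\nabla B,\qquad \partial_tB=\operatorname{curl}(u\times B)+\varepsilon\Delta B,\\
\operatorname{div}u=\operatorname{div}B=0,\\
u=u_{TC},\quad B_r=0,\quad \hat r\times\operatorname{curl}B=0\quad\text{on the walls}.
\end{gathered}\tag{1}
$$

### Previous results

Navarro-Fernández and Villringer [NV2] proved that $u_{TC}$ has a magnetic eigenmode with growth rate of order $\varepsilon^{1/3}$. This confirmed the asymptotics of Gilbert [G] and of Ruzmaikin, Sokoloff and Shukurov [RSS].

In [NV1], using the method of [FPS], they proved that $(u_{TC},0)$ is nonlinearly unstable in $L^p$ for $1<p<\infty$. If moreover $\nu\gg\|u_{TC}\|_{W^{1,\infty}}$, they obtain $\|B(t_\star)\|_{L^p}\ge\chi$ at one time $t_\star$. The dependence of $\chi$ on $\varepsilon$ is left there as a question. This is the best nonlinear result for (1) that I know of.

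Gérard-Varet [GV] and Gérard-Varet and Rousset [GR] proved finite-time nonlinear dynamo instabilities for forced flows depending on a small parameter. The smooth fast dynamo of Coti Zelati, Sorella and Villringer [CSV] concerns the linear induction equation with prescribed velocity. None of these results describes what happens after the growth phase. Saturation of helical dynamos has been studied by formal asymptotics [BG, NPF] and numerically [DSB], but I know of no earlier proof.

### Results

Given nonzero integers $m,k$, call $(u,B)$ *symmetric* if its cylindrical components are functions of $r$ and $\varphi=m\theta+kz\in\mathbb R/2\pi\mathbb Z$, with only even harmonics in $\varphi$ for $u$ and only odd harmonics for $B$. System (1) preserves this class.

Let $\mathbb A$ be the direct sum of the Stokes operator and the magnetic operator $-\Delta$, acting on symmetric perturbations. We use the phase space $\mathcal Z=D(\mathbb A^{7/8})\subset H^{7/4}$.

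**Theorem 1.** There is $\varepsilon_0>0$ with the following property. For each $\varepsilon\le\varepsilon_0$ there are integers $|m|,|k|\asymp\varepsilon^{-1/3}$ and a rate $\Lambda\asymp\varepsilon^{1/3}$ such that, for every $\nu\ge\varepsilon^{1/3}$, system (1) has a smooth symmetric solution $(u,B)$, defined for all $t\in\mathbb R$, satisfying (a)–(c). The number $\varepsilon_0$ and all implied constants depend only on $R_1,R_2,a_1,a_2$.

**(a) Size.** For all $t\in\mathbb R$ and $1\le p\le\infty$,
$$\|B(t)\|_{L^p}\asymp\sqrt\nu\;\varepsilon^{\frac1{3p}}\min(1,e^{\Lambda t}),\qquad \|u(t)-u_{TC}\|_{L^\infty}\lesssim\varepsilon^{1/2}\min(1,e^{2\Lambda t}).$$

**(b) Saturation.** There is a smooth time-periodic solution $(u_*,B_*)$ whose components depend only on $r$ and $\varphi+\alpha t$, with $\alpha\asymp\varepsilon^{1/3}$. For every $j$,
$$\|(u-u_{TC},B)(t)\|_{C^j}\le C_{j,\varepsilon,\nu}\,e^{\Lambda t},\qquad \|(u-u_*,B-B_*)(t)\|_{C^j}\le C_{j,\varepsilon,\nu}\,e^{-\Lambda t}.$$

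**(c) Stability.** The wave $(u_*,B_*)$ is orbitally asymptotically stable in $\mathcal Z$. Every sufficiently small perturbation of $(u_{TC},0)$ in $\mathcal Z$, outside a manifold of codimension two, gives a global solution converging to a translate of the wave. This includes arbitrarily small purely magnetic perturbations. The neighbourhoods here may depend on $\varepsilon$ and $\nu$.

Taking $(u,B)(-t_\star)$ as initial datum gives the following strengthening of the main theorem of [NV1].

**Corollary 2.** Let $\varepsilon\le\varepsilon_0$ and $\nu\ge\varepsilon^{1/3}$. For every $j$ and all $\delta\le\delta_0(j,\varepsilon,\nu)$, there is a datum $\delta$-close to $(u_{TC},0)$ in $C^j$ whose solution is global and smooth and satisfies
$$\|B(t)\|_{L^p}\asymp\sqrt\nu\,\varepsilon^{1/(3p)}\qquad\text{for all }t\ge t_\star\text{ and }1\le p\le\infty,$$
where $t_\star\asymp\varepsilon^{-1/3}\log(1/\delta)$.

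Thus the field persists for all time, the constant $\chi$ is quantified, and $\chi$ is independent of $\varepsilon$ when $p=\infty$. Every fixed viscosity is allowed, and $\nu$ may tend to zero with $\varepsilon$.

Section 8 adds two complements. The qualitative magnetic instability holds for all $\nu>0$, and no magnetic eigenmode grows faster than $C\varepsilon^{1/3}$. I do not claim stability under non-symmetric perturbations, or that other solutions cannot reach larger $L^p$ norms.

### Method and conventions

We choose $(m,k)$ so that exactly one pair of symmetric modes is weakly unstable. These modes live in a layer of width $\varepsilon^{1/3}$. Far from the walls, the cubic (Landau) coefficient of their amplitude equation vanishes at leading order, by parity. We therefore place the layer a large but bounded number of widths from the inner wall. The wall breaks the parity and produces a coefficient whose sign can be computed by hand. A contraction argument on the whole time axis then gives the solution.

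We use standard local well-posedness in $H^1$, weak–strong uniqueness and parabolic smoothing for (1); see [ST].

Until Section 7, the constants $c,C$ depend only on $R_1,R_2,a_1,a_2$. We first take a parameter $L_0$ large, and then take $\varepsilon$ small depending on $L_0$. The symbol $o(1)$ refers to $\varepsilon\to0$ at fixed $L_0$, uniformly in $\nu\ge\varepsilon^{1/3}$. Put
$$\zeta=e^{i\pi/4},\qquad K_c^2=1-2^{-1/2},\qquad \mu_0=e^{-L_0^{3/2}},\qquad \eta=e^{-L_0^2/12}.$$

## 2. The rescaled equations

### Choice of wave numbers

For $ma_1>0$ and $ka_2>0$, the function $\omega(r)=u_{TC}\cdot\nabla\varphi$ has its critical point at $r_0=(2ma_1/(ka_2))^{1/2}$. Define
$$\ell=\Big(\frac{\varepsilon}{2ma_1}\Big)^{1/4},\quad w=r_0\ell,\quad M=m\ell,\quad N=kw,\quad K^2=M^2+N^2,\quad L=\frac{r_0-R_1}{w}.$$
Then
$$K^2=\Big(\frac{\varepsilon|m|^3}{2|a_1|}\Big)^{1/2}\Big(1+\frac{4a_1^2}{a_2^2r_0^2}\Big).$$
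Take $|m|$ maximal such that this expression, with $r_0$ replaced by $R_1$, is at most $K_c^2-\mu_0$. Then take $|k|$ maximal such that $L=(1-R_1/r_0)/\ell\ge L_0$.

We have $|k|\asymp|m|\asymp\varepsilon^{-1/3}$, and changing $k$ by one changes $R_1/r_0$ by $O(\varepsilon^{1/3})$. Hence
$$\ell\asymp\varepsilon^{1/3},\qquad |M|,|N|\asymp1,\qquad L_0\le L\le L_0+C,\qquad K^2=K_c^2-\mu_0+o(1).\tag{2}$$
We assume $\ell\le\eta$.

### Magnetic potentials

A symmetric divergence-free field $B$ corresponds to a unique pair $(\Psi,\Gamma)$ with odd harmonics, through
$$rB_r=\Psi_\varphi,\qquad mB_\theta+krB_z=-\Psi_r,\qquad rB_\theta=\Gamma .$$
Let $\Delta_*=\partial_r^2-r^{-1}\partial_r+(m^2r^{-2}+k^2)\partial_\varphi^2$. Since $r\operatorname{curl}(u\times B)_r=-\partial_\varphi(u\cdot\nabla\Psi)$, the $r$ and $\theta$ components of the induction equation read
$$
\begin{aligned}
\partial_t\Psi+u\cdot\nabla\Psi&=\varepsilon\Delta_*\Psi-2\varepsilon mr^{-2}\Gamma,\\
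\partial_t\Gamma+r^2u\cdot\nabla(\Gamma/r^2)&=\varepsilon\Delta_*\Gamma+2\varepsilon mr^{-2}\Psi_{\varphi\varphi}+r^2B\cdot\nabla(u_\theta/r).
\end{aligned}\tag{3}
$$
The boundary conditions are $\Psi=\Gamma_r=0$.

Conversely, these imply the full induction problem. Put $E=\varepsilon\operatorname{curl}B-u\times B$. The field $\partial_tB+\operatorname{curl}E$ is divergence-free, has odd harmonics, and has zero $r$ and $\theta$ components. Since $k\ne0$, it vanishes. Moreover
$$mE_z-krE_\theta=-\partial_t\Psi,\qquad E_z=\varepsilon r^{-1}(\Gamma_r-m\partial_\varphi B_r)-u_rB_\theta+u_\theta B_r .$$
Both expressions vanish on the walls. So $\hat r\times E=0$ there, which is the remaining boundary condition.

### Layer variables

Set
$$r=r_0+wx,\qquad \rho=r/r_0=1+\ell x,\qquad \tau=\varepsilon t/w^2,\qquad \phi=\varphi-\omega(r_0)t .$$
The variable $x$ ranges over an interval $I$ with left endpoint $-L$ and length $\asymp\ell^{-1}$, on which $\rho\asymp1$. With $\Gamma_0=(\nu\varepsilon/\ell^3)^{1/2}\asymp\sqrt\nu$, write
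$$u=u_{TC}+\frac\varepsilon wV,\qquad \Psi=-m\ell^2\Gamma_0\psi,\qquad \Gamma=\Gamma_0H,\qquad B=\frac{\Gamma_0}{r_0}b,\qquad X=(\psi,H).$$
We use the notation
$$V^\phi=MV_\theta/\rho+NV_z,\qquad V^\perp=(-V_\theta,V_r,0),\qquad \{\psi,f\}=\psi_\phi f_x-\psi_xf_\phi .$$
Then
$$b_r=-M\ell\psi_\phi/\rho,\qquad b_\theta=H/\rho,\qquad b^\phi=M\ell\psi_x/\rho.\tag{4}$$
The rescaled shear is
$$Q(x)=\frac{w^2}{\varepsilon}\big(\omega(r)-\omega(r_0)\big)=\frac{\rho^{-2}-1+2\log\rho}{2\ell^2},\qquad Q'=\frac{1+\rho}{\rho^3}\,x .$$
In particular $Q\asymp x^2$ and $Q=x^2+O(\ell|x|^3)$.

Let $\sigma=\varepsilon/\nu$. From now on $\nabla$ and $\Delta$ act in the cylinder dilated by $1/w$. Substitution in (1) and (3) gives the exact system
$$\partial_\tau X=\mathcal LX+\mathcal N(V,X),\qquad \sigma(\partial_\tau V+V\cdot\nabla V)+\mathcal SV+\nabla P=F(X,X).\tag{5}$$
Here $\operatorname{div}V=0$, the boundary conditions are $V=0$ and $\psi=H_x=0$, and
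$$
\begin{aligned}
\mathcal LX&=\Big(\partial_x^2-\frac\ell\rho\partial_x+\Big(\frac{M^2}{\rho^2}+N^2\Big)\partial_\phi^2-Q\partial_\phi\Big)X+\frac1{\rho^2}\big(2H,\ \psi_\phi-2M^2\ell^2\psi_{\phi\phi}\big),\\
\mathcal N(V,X)&=-(V_r\partial_x+V^\phi\partial_\phi)X+\ell\,\big(0,\ 2V_rH/\rho-M\rho\{\psi,V_\theta/\rho\}\big),\\
\mathcal SV&=-\Delta V+\sigma Q\partial_\phi V+\frac{w^2}\nu\big(-2\Omega V_\theta,\ (2\Omega+r\Omega')V_r,\ a_2V_r/r\big),\\
F(X,\tilde X)&=\ell^{-1}\,b\cdot\nabla\tilde b=-\frac M\rho\{\psi,\tilde b\}+\frac{b_\theta}{\rho}\,\tilde b^\perp .
\end{aligned}
$$
The hypothesis $\nu\ge\varepsilon^{1/3}$ is used only through
$$\sigma\le C\ell^2,\qquad w^2/\nu\le C\ell.\tag{6}$$

## 3. The magnetic spectrum

Write $\|\cdot\|$ for the $L^2(I)$ norm, $f_n$ for the coefficient of $e^{in\phi}$ in $f$, and $\mathcal L_n$ for the action of $\mathcal L$ on that harmonic. For $n\neq0$ put
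$$\|f\|_{[n]}=\|f''\|+|n|\|f'\|+n^2\|f\|+\big\||nx|^{2/3}f\big\|.$$
The first lemma uses the level-set argument familiar from enhanced dissipation; compare [CG].

**Lemma 3.** For $n\ne0$, $\operatorname{Re}z\ge-1$, and $X\in H^2(I)$ satisfying the boundary conditions,
$$\|X\|_{[n]}+|z|^{1/3}\|X\|\le C\|(z-\mathcal L_n)X\|+C|n|\|X\|.\tag{7}$$

*Proof.* Let $\operatorname{Re}z\ge0$, let the scalar $f$ satisfy Dirichlet or Neumann conditions, and put
$$G=-f''+\big(z+n^2(M^2\rho^{-2}+N^2)+inQ\big)f .$$
We show that $\|G\|\le1$ implies $\|f\|_{[n]}+|z|^{1/3}\|f\|\le C$. Applying this at $z+1$ to both components gives (7), after absorbing $\ell\|X'\|+\ell^2n^2\|X\|$.

Set $q=\operatorname{Im}z+nQ$, $A=|n|+|n\operatorname{Im}z|^{1/6}$ and $E=A^2\|f\|$. The real part of $\langle G,f\rangle$ gives
$$\|f'\|^2+(\operatorname{Re}z+n^2)\|f\|^2\le C\|f\|,\qquad\text{so}\quad A\|f'\|\le CE^{1/2}.\tag{8}$$
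Since $|nx|^2\le C|n|\,|nQ|\le C(A|q|+A^6)$, we have
$$|q'|\le C(A^3+A|q|),\qquad |nx|^{2/3}\le C(A^2+|q|).\tag{9}$$
The imaginary part of $\langle G,qf\rangle$ now gives $\|qf\|^2\le\|qf\|+C(E+\|qf\|)E^{1/2}$. Thus
$$\|qf\|^2\le C(1+E^{3/2}).\tag{10}$$

If $A\le2|n|$, then $E\le C$ by (8).

Otherwise $|\operatorname{Im}z|\ge|n|^5$ and $A\le2|n\operatorname{Im}z|^{1/6}$, so $A^2\le4|\operatorname{Im}z|$. On the set $S=\{|q|\le A^2/8\}$ we then have $|nQ|\ge|\operatorname{Im}z|/2$, and hence $|q'|\ge cA^3$. As $q$ is monotone on each side of $0$, it follows that $|S|\le C/A$. Also (8) gives $\|f\|_\infty^2\le C\|f\|^{3/2}$. Therefore
$$E^2\le A^4|S|\,\|f\|_\infty^2+64\|qf\|^2\le C(1+E^{3/2}),$$
and again $E\le C$.

Now (8)–(10) bound all the required terms except $\|f''\|$, using $|z|^{1/3}\le1+\operatorname{Re}z+A^2$. The equation then bounds $\|f''\|$. ∎

Fix a smooth, even, real cutoff $\chi_0$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Following the Gaussian ansatz of [G, RSS], define
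$$g=e^{-\zeta x^2/2},\qquad g_L=\chi_0(x/L)\,g,\qquad \Phi_0=(\sqrt2\,\bar\zeta,\,1)\,g_L,$$
$$\Phi_0^*(X)=\frac{1}{2\int_{\mathbb R}g^2}\int g_L\Big(\frac{\zeta}{\sqrt2}\psi+H\Big)dx .$$

**Lemma 4.** The operator $\mathcal L_1$ has a simple eigenvalue $\lambda=\mu+i\omega_1$, with $\mu\in[\mu_0/2,2\mu_0]$ and $\omega_1=K_c^2+O(\eta)$. Its spectral projection is $X\mapsto\Phi^*(X)\Phi$, where
$$\|\Phi-\Phi_0\|_{[1]}+\|\Phi^*-\Phi_0^*\|_{(L^2)^*}\le C\eta .$$
For odd $n\ge1$ and $\operatorname{Re}z\ge-1$,
$$\|(z-\mathcal L_n)^{-1}G\|_{[n]}\le C\|G\|,\tag{11}$$
where for $n=1$ the operator is restricted to $\ker\Phi^*$. Negative $n$ follow by conjugation.

*Proof.* As $L\to\infty$, $\ell\to0$ and $K\to K_c$, the coefficients of $\mathcal L_n$ converge locally uniformly to those of
$$\mathcal L_n^\infty=\partial_x^2-inx^2-n^2K_c^2+\begin{pmatrix}0&2\\ in&0\end{pmatrix}\qquad\text{on }\mathbb R .$$
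The eigenvalues of $-\partial_x^2+inx^2$ on $L^2(\mathbb R)$ are $\zeta\sqrt n(2j+1)$, $j\ge0$, and they are algebraically simple [D]. Diagonalising the matrix, we find that the eigenvalues of $\mathcal L_n^\infty$ are
$$-n^2K_c^2+\zeta\sqrt n\,(\pm\sqrt2-1-2j).$$
For odd $n\geq 1$, all have real part less than $-1$, except the simple eigenvalue $iK_c^2$ of $\mathcal L_1^\infty$. Let $\mathbb D$ be the open disc of radius $1/2$ about $iK_c^2$.

*Step 1: the resolvent.* We claim that $\|X\|_{[n]}\le C\|(z-\mathcal L_n)X\|$ for $\operatorname{Re}z\ge-1$, provided $z\notin\mathbb D$ when $n=1$.

Otherwise there is a sequence with $L\to\infty$, $\ell\to0$, $K\to K_c$, $\|X\|_{[n]}=1$ and $(z-\mathcal L_n)X\to0$. By (7) and $n^2\|X\|\le1$, the numbers $n$ and $z$ stay bounded and $\|X\|\ge c$. The $H^2$ bound and the weight $|x|^{2/3}$ give a subsequence which, extended by zero, converges strongly in $L^2(\mathbb R)$. Its limit is an eigenfunction of $\mathcal L_n^\infty$ with an eigenvalue not in the list above. This proves the claim.

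Since $\mathcal L_n$ has compact resolvent, $z-\mathcal L_n$ is invertible for these $z$.

*Step 2: the rank.* Let $\mathcal P$ be the Riesz projection of $\mathcal L_1$ for $\mathbb D$. By Step 1,
$$\|\mathcal PX\|_{[1]}+\|\mathcal L_1\mathcal PX\|\le C\|X\|.$$
Suppose $\operatorname{rank}\mathcal P\ge2$ along a sequence as above. Choose an orthonormal basis of a two-dimensional invariant subspace of its range. By the same compactness, these bases converge to a basis of a two-dimensional invariant subspace of $\mathcal L_1^\infty$ with spectrum in $\overline{\mathbb D}$. This contradicts simplicity. So $\operatorname{rank}\mathcal P\le1$.

*Step 3: the eigenpair.* Let $\lambda_0=(\sqrt2-1)\zeta-K^2$. We have $g''-ix^2g=-\zeta g$. For $n=1$, the vectors $(\sqrt2\bar\zeta,1)$ and $(\zeta/\sqrt2,1)$ are right and left eigenvectors of the matrix, with eigenvalue $\sqrt2\zeta$. Since $|g|=e^{-x^2/(2\sqrt2)}$ and $\ell\le\eta$, it follows that
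$$\|(\mathcal L_1-\lambda_0)\Phi_0\|\le C\eta,\qquad |\Phi_0^*((\mathcal L_1-\lambda_0)X)|\le C\eta\|X\|,\qquad \Phi_0^*(\Phi_0)=1+O(\eta).$$
Integrating the resolvent over $\partial\mathbb D$ gives $\|\mathcal P\Phi_0-\Phi_0\|_{[1]}\le C\eta$ and $\|\Phi_0^*\mathcal P-\Phi_0^*\|\le C\eta$. So the rank is one, and we take
$$\Phi=\mathcal P\Phi_0,\qquad \Phi^*=\Phi_0^*\mathcal P/\Phi_0^*(\Phi).$$
Then $\lambda-\lambda_0=\Phi^*((\mathcal L_1-\lambda_0)\Phi_0)=O(\eta)$. Together with (2) and $\eta\ll\mu_0$, this locates $\lambda$.

Finally, $(z-\mathcal L_1)^{-1}(1-\mathcal P)$ is holomorphic in $\mathbb D$. The maximum principle gives (11) there. ∎

## 4. The velocity operator and the nonlinear terms

For functions of $(x,\phi)$ set
$$|f|_2^2=\sum_n(1+n^2)\|f_n\|^2,\qquad |f|_\infty^2=\sum_n(1+n^2)\|f_n\|_{L^\infty}^2 .$$
The space $\ell^2$ with weight $1+n^2$ is a convolution algebra contained in $\ell^1$. Hence
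$$|fh|_2\le C|f|_\infty|h|_2,\qquad \sup|f|\le C|f|_\infty\le C(|f|_2+|f_x|_2).$$

Let $\mathcal V_n$ be the space of profiles $U\in H_0^1(I)^3$ satisfying $\rho^{-1}(\rho U_r)'+inU^\phi=0$, with squared norm $\|U'\|^2+n^2\|U\|^2$. Note that $U_r=0$ for $U\in\mathcal V_0$. Forces act on $\mathcal V_n$ by $U\mapsto\int F\cdot\bar U\rho\,dx$, which removes the pressure.

We use the following spaces of real fields, and their complexifications. All four norms are equivalent to Hilbert norms, with absolute constants.

- $\mathcal H$ consists of pairs $X$ with odd harmonics, with norm $|X|_2$.
- $\mathcal D$ consists of such pairs satisfying the boundary conditions, with squared norm $\sum(1+n^2)\|X_n\|_{[n]}^2$.
- $\mathcal V$ consists of velocities with even harmonics, with squared norm $\sum(1+n^2)\|V_n\|_{\mathcal V_n}^2$.
- $\mathcal F$ consists of forces with even harmonics, with squared norm $\sum(1+n^2)\|F_n\|_{\mathcal V_n^*}^2$.

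Since $|I|\asymp\ell^{-1}$,
$$\ell|V|_2+\ell^{1/2}|V|_\infty+|V-V_0|_\infty\le C\|V\|_{\mathcal V},\qquad \|F\|_{\mathcal F}\le C\ell^{-1}|F|_2.\tag{12}$$

**Lemma 5.** There is $\gamma\in(0,1]$, depending only on $R_1,R_2,a_1,a_2$, such that
$$\|(\sigma z+\mathcal S_n)^{-1}\|_{\mathcal V_n^*\to\mathcal V_n}\le C\qquad\text{for all even }n\text{ and }\operatorname{Re}z\ge-\gamma .$$
Moreover,
$$\|\mathcal N(V,X)\|_{\mathcal H}\le CL^{1/2}\|V\|_{\mathcal V}\|X\|_{\mathcal D},\qquad \|F(X,\tilde X)\|_{\mathcal F}\le C\|X\|_{\mathcal D}\|\tilde X\|_{\mathcal D},$$
$$\sigma\|V\|_{\mathcal F}+\sigma\|\partial_\phi V\|_{\mathcal F}\le C\|V\|_{\mathcal V},\qquad \sigma\|V\cdot\nabla\tilde V\|_{\mathcal F}\le C\|V\|_{\mathcal V}\|\tilde V\|_{\mathcal V}.$$

*Proof.* The quadratic form of $-\Delta$ on $\mathcal V_n$ is
$$\int\big(|U'|^2+N^2n^2|U|^2+\rho^{-2}|inMU+\ell U^\perp|^2\big)\rho\,dx\ \ge\ c\|U\|_{\mathcal V_n}^2 .$$
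The term $\sigma Q\partial_\phi$ is skew. The last term of $\mathcal S$ contributes nothing when $n=0$, because $U_r=0$. When $n\ne0$ it contributes $O(\ell)\|U\|_{\mathcal V_n}^2$, by (6). Also $\sigma\|U\|^2\le C\|U'\|^2$, by (6) and Poincaré's inequality. For small $\gamma$, the Lax–Milgram lemma gives the resolvent bound.

For the products, (4) gives
$$|X|_\infty+|\partial X|_\infty+|b|_\infty+|b|_2+|\partial b|_2\le C\|X\|_{\mathcal D},\qquad \partial\in\{\partial_x,\partial_\phi\}.$$
Together with (12), this bounds every term of $\mathcal N$ except $V_0^\phi\partial_\phi X$. For that term use
$$|V_0(x)|\le(x+L)^{1/2}\|V_0'\|,\qquad |n||x|^{1/2}\le|nx|^{2/3}+n^2 .$$

Likewise $|F(X,\tilde X)|_2\le C\|X\|_{\mathcal D}\|\tilde X\|_{\mathcal D}$, which handles the nonzero harmonics of $F$. The zero harmonic of $\{\psi,\tilde b\}$ is $\partial_x(\psi_\phi\tilde b)_0$, and we integrate it by parts against the test field. Test fields in $\mathcal V_0$ have no radial component, so the only other term is $b_\theta\tilde b_r/\rho$. It carries a factor $\ell$ by (4), which compensates the loss in (12).

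The last two estimates follow from (6), (12) and $|V\cdot\nabla\tilde V|_2\le C|V|_\infty\|\tilde V\|_{\mathcal V}$. ∎

## 5. The sign of the Landau coefficient

Define
$$\Theta=\Phi e^{i\phi}+\bar\Phi e^{-i\phi},\qquad W^0=(\sigma\omega_1\partial_\phi+\mathcal S)^{-1}F(\Theta,\Theta),\qquad \mathsf c_0=\Phi^*\big(\mathcal N(W^0,\Theta)_1\big).$$
By Lemma 5, $\|W^0\|_{\mathcal V}\le C$.

**Lemma 6.** The number $\beta=-\operatorname{Re}\mathsf c_0$ satisfies $e^{-3L_0}\le\beta\le1$.

*Proof.* Replace $\Phi,\Phi^*$ by $\Phi_0,\Phi_0^*$ in the three definitions above. By Lemmas 4 and 5, this changes $\mathsf c_0$ by $O(L^{1/2}\eta)$. Call the resulting velocity $W$. It has only the harmonics $0,\pm2$.

We compute the limit of the modified coefficient along any sequence with $\varepsilon\to0$ and $L_0$ fixed. After passing to a subsequence, $L,M,N$ converge, and we keep the same letters for their limits. The part of $\mathcal N$ with the prefactor $\ell$ contributes $o(1)$.

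*Step 1: the mean flow does not contribute.* Put $T=\ell^{-1}(b_rb)_0$, so that $\|T\|_{L^1}\le C$. Since $F=\ell^{-1}\operatorname{div}(b\otimes b)$, the equations for $W_0$ are
$$-\big(\rho^3(W_{0,\theta}/\rho)'\big)'=(\rho^2T_\theta)',\qquad -(\rho W_{0,z}')'=(\rho T_z)'.$$
Hence
$$(W_{0,\theta}/\rho)'=-T_\theta/\rho+c_1\rho^{-3},\qquad W_{0,z}'=-T_z+c_2/\rho .$$
The Dirichlet conditions and $|I|\asymp\ell^{-1}$ force $c_1,c_2=O(\ell)$. By (4),
$$(W_0^\phi)'=-\ell^{-1}(b_rb^\phi)_0+O(\ell)=O(\ell).$$
So $W_0^\phi=O(\ell L)$ on the support of $g_L$. Also $W_{0,r}=0$. The contribution of $W_0$ is therefore $o(1)$.

*Step 2: the second harmonic.* Put $\kappa=2K$. The profiles $W_2$ are bounded in $H^1$. After aligning the left endpoints, a subsequence converges weakly in $H_0^1(-L,\infty)$. Let $h$ be the limit of the radial component. By incompressibility, $W_2^\phi$ tends to $ih'/2$, so $h\in H_0^2(-L,\infty)$.

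By (4) and the formula for $F$,
$$F_{2,r}=-g_L^2+o(1),\qquad F_2^\phi=o(1).$$
For $f\in C_c^\infty(-L,\infty)$, test the equation for $W_2$ with the element of $\mathcal V_2$ given by
$$U_r=\frac f\rho,\qquad (U_\theta,U_z)=\frac{if'}{2\rho}\,\frac{(M/\rho,\,N)}{M^2/\rho^2+N^2}.$$
By (6), only the Laplacian and the force survive in the limit. We obtain
$$\int\big(\kappa^{-2}h''\bar f''+2h'\bar f'+\kappa^2h\bar f\big)=-\int g_L^2\bar f .$$
Thus $(\partial_x^2-\kappa^2)^2h=-\kappa^2g_L^2$, with $h=h'=0$ at $x=-L$. The unique solution in $H^2$ is
$$h(x)=-\kappa^2\int(G_0-G_1)(x,x')\,g_L(x')^2\,dx',$$
where, with $y=x+L$ and $y'=x'+L$,
$$G_0=\frac{(1+\kappa|x-x'|)\,e^{-\kappa|x-x'|}}{4\kappa^3},\qquad G_1=\frac{\big(1+\kappa(y+y')+2\kappa^2yy'\big)e^{-\kappa(y+y')}}{4\kappa^3}.$$
Indeed, $G_0$ is the fundamental solution on the line. The function $G_1$ is the decaying homogeneous solution with the same value and slope as $G_0$ at $y=0$.

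*Step 3: evaluation.* The first harmonic of $\mathcal N$ tends weakly to $-(h\bar\Phi_0'+\frac12h'\bar\Phi_0)$, and $\bar\Phi_0=(\sqrt2\zeta,1)\bar g_L$. So the limiting coefficient is
$$\mathsf c_\infty=-\frac{1+i}{2\int g^2}\int\big(h\bar g_L'+\tfrac12h'\bar g_L\big)g_L=-\frac{\zeta^3}{2\int g^2}\int h\,x\,|g_L|^2 .$$
For the second equality we integrated by parts and used $\bar g_L'g_L-\bar g_Lg_L'=i\sqrt2\,x|g_L|^2$.

The part of $h$ coming from $G_0$ is even, so it contributes exactly zero. For $|x|,|x'|\le L$,
$$G_1=\frac{L^2e^{-2\kappa L}}{2\kappa}\,e^{-\kappa(x+x')}\Big(1+O\Big(\frac{1+|x|+|x'|}L\Big)\Big).$$
Moreover,
$$\frac{\int_{\mathbb R} e^{-\kappa x}g^2}{\int_{\mathbb R} g^2}=e^{K^2\bar\zeta},\qquad I_\kappa:=-\int_{\mathbb R}xe^{-\kappa x}|g|^2=\int_{\mathbb R}x\sinh(\kappa x)|g|^2\ge c .$$
Therefore
$$\mathsf c_\infty=\frac\kappa4\,L^2e^{-2\kappa L}\Big(I_\kappa\,\zeta^3e^{K^2\bar\zeta}+O(1/L)\Big).$$
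The argument of $\zeta^3e^{K^2\bar\zeta}$ is $3\pi/4-K^2/\sqrt2$. Since $K^2<0.3$, it lies in $[2,3\pi/4]$, where the cosine is negative. Hence $-\operatorname{Re}\mathsf c_\infty\asymp L^2e^{-4KL}$.

The lemma follows, because $4K<2.2$, $L_0\le L\le L_0+C$, and $L^{1/2}\eta\ll e^{-3L_0}$. ∎

## 6. Construction of the solution

Below, $D$ denotes any constant bounded by $Ce^{CL_0}$. For example, $\beta^{-1}\le D$. Since $\mu\asymp e^{-L_0^{3/2}}$, each quantity $D\mu^a$ with fixed $a>0$ is as small as we wish once $L_0$ is large.

### Separating amplitude and phase

Let $\Pi X=X-2\operatorname{Re}\big(\Phi^*(X_1)\Phi e^{i\phi}\big)$, and put
$$\mathcal E=\Pi\mathcal D\times\mathcal V,\qquad \mathcal G=\Pi\mathcal H\times\mathcal F .$$
We look for a solution of the form
$$X=\sqrt s\,(\Theta+Y)(\tau,x,\phi+\vartheta),\qquad V=s\,W(\tau,x,\phi+\vartheta),\qquad W=W^0+\tilde W.\tag{13}$$
The unknowns are $s(\tau)>0$, $\vartheta(\tau)\in\mathbb R$ and $Z(\tau)=(Y,\tilde W)\in\mathcal E$. Put
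$$\mathsf c(Z)=\Phi^*\big(\mathcal N(W,\Theta+Y)_1\big)=\mathsf c_R+i\mathsf c_I,$$
so that $\mathsf c(0)=\mathsf c_0$. Applying $\Phi^*$ and $\Pi$ to the magnetic equation shows that (5) is equivalent to
$$\dot s=2s(\mu+s\mathsf c_R),\qquad \dot\vartheta=\omega_1+s\mathsf c_I,\qquad \mathcal T(\partial_\tau)Z=\mathcal R(s,Z),\tag{14}$$
where
$$\mathcal T(z)Z=\begin{pmatrix}(z+\omega_1\partial_\phi-\mathcal L)Y\\ \big(\sigma(z+\omega_1\partial_\phi)+\mathcal S\big)\tilde W-F(\Theta,Y)-F(Y,\Theta)\end{pmatrix},$$
$$\mathcal R(s,Z)=\begin{pmatrix}-\mu Y-s(\mathsf c_R+\mathsf c_I\partial_\phi)Y+s\,\Pi\mathcal N(W,\Theta+Y)\\ -\sigma\big[2\mu W+s(2\mathsf c_R+\mathsf c_I\partial_\phi)W+sW\cdot\nabla W\big]+F(Y,Y)\end{pmatrix}.$$
By Lemma 5,
$$\mathcal R(s,Z)=\mu P_1(Z)+sP_2(Z)+(0,F(Y,Y)),\tag{15}$$
where $P_1,P_2:\mathcal E\to\mathcal G$ are polynomials of degree at most three, with coefficients of norm at most $D$. The same is true of $\mathsf c:\mathcal E\to\mathbb C$.

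The operator $\mathcal T(z)$ is triangular, and $\omega_1\partial_\phi$ only shifts $\operatorname{Im}z$ on each harmonic. So Lemmas 4 and 5 give
$$\|\mathcal T(z)^{-1}\|_{\mathcal G\to\mathcal E}\le C\qquad\text{for }\operatorname{Re}z\ge-\gamma.\tag{16}$$

### The linear problem on the time axis

For $a\in\{0,\mu\}$ and functions of $\tau\in\mathbb R$ with values in $\mathbb R$, $\mathcal E$ or $\mathcal G$, set
$$[f]_a=\sup_{j\in\mathbb Z}e^{aj}\|f\|_{H^1((j,j+1))}.$$
Products obey $[fh]_a\le C[f]_0[h]_a$. We may assume $\mu\le\gamma/2$.

**Lemma 7.** If $[G]_0<\infty$, the equation $\mathcal T(\partial_\tau)Z=G$ has a unique solution $Z=\mathcal KG$ with $[Z]_0<\infty$. It satisfies $[Z]_a\le C[G]_a$ for $a\in\{0,\mu\}$. If $G$ is constant in time, so is $Z$.

*Proof.* Suppose first that $G$ is supported in $(i-1,i+1)$, with $i\in\mathbb Z$. Define $Z$ as the inverse Laplace transform of $\mathcal T(z)^{-1}\hat G(z)$. By holomorphy and (16), all vertical lines in the strip $|\operatorname{Re}z|\le\gamma$ give the same function. Plancherel's theorem on the two boundary lines gives
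$$\|Z\|_{H^1((j,j+1))}\le Ce^{-\gamma|i-j|}\|G\|_{H^1}.$$
Summing over a partition of unity gives existence and both bounds.

For uniqueness, let $Z$ solve the homogeneous equation with $[Z]_0<\infty$, and cut it off near $\tau=\pm R$. The result has compact support, so it is given by the same Laplace formula. Its forcing is bounded and supported near $\pm R$. Letting $R\to\infty$ gives $Z=0$.

For constant $G$, the solution is $\mathcal T(0)^{-1}G$. ∎

### The fixed point

Let $\mathcal B=\{Z:[Z]_0\le\mu^{2/3}\}$. On $\mathcal B$ we have $|\mathsf c(Z)-\mathsf c_0|\le D\mu^{2/3}\le\beta/2$. Consequently
$$J[Z](\tau):=-2\int_0^\infty e^{-2\mu\xi}\,\mathsf c_R(Z(\tau-\xi))\,d\xi\ \in\ \Big[\frac\beta{2\mu},\frac{3\beta}{2\mu}\Big].$$
The first equation in (14) is linear in $1/s$. For $\iota\in\{0,1\}$ it is solved by
$$s_\iota[Z]=\big(\iota e^{-2\mu\tau}+J[Z]\big)^{-1}\in(0,2\mu/\beta].\tag{17}$$
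For $Z,\hat Z\in\mathcal B$ and $a\in\{0,\mu\}$,
$$|s_\iota[Z]-s_\iota[\hat Z]|\le(2\mu/\beta)^2\,|J[Z]-J[\hat Z]|\le D\mu\,e^{-a\tau}[Z-\hat Z]_a .$$
The differential equation controls the time derivatives, so
$$[s_\iota[Z]]_0\le D\mu,\qquad \big[s_\iota[Z]-s_\iota[\hat Z]\big]_a\le D\mu\,[Z-\hat Z]_a .$$

Define $\mathcal M_\iota(Z)=\mathcal K\mathcal R(s_\iota[Z],Z)$. By (15) and Lemma 7,
$$[\mathcal M_\iota(Z)]_0\le D\mu,\qquad [\mathcal M_\iota(Z)-\mathcal M_\iota(\hat Z)]_a\le D\mu^{2/3}[Z-\hat Z]_a.\tag{18}$$
For large $L_0$, both maps are contractions of $\mathcal B$. Their fixed points give solutions of (14).

**The wave ($\iota=0$).** The map $\mathcal M_0$ preserves constant functions, so its fixed point $Z_*$ is constant. Hence $s$ and $\dot\vartheta$ are constant too:
$$s=s_*=-\mu/\mathsf c_R(Z_*),\qquad \vartheta=\omega_*\tau,\qquad \omega_*=\omega_1+O(D\mu).$$

**The connecting solution ($\iota=1$).** Let $Z$ be the fixed point of $\mathcal M_1$, and let $s=s_1[Z]$. The function $s_1[Z_*]=(e^{-2\mu\tau}+1/s_*)^{-1}$ is explicit and satisfies $[s_1[Z_*]-s_*]_\mu<\infty$. Therefore $[\mathcal M_1(Z_*)-Z_*]_\mu<\infty$.

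Iterating $\mathcal M_1$ from $Z_*$ and using (18) with $a=\mu$, we obtain
$$[Z-Z_*]_\mu+[s-s_*]_\mu<\infty.\tag{19}$$
It follows that $\dot\vartheta-\omega_*=O(e^{-\mu\tau})$. We choose the constant of integration so that $\vartheta-\omega_*\tau=O(e^{-\mu\tau})$ as $\tau\to+\infty$.

Both solutions give pairs $(u,B)\in H^1_{\rm loc}(\mathbb R;H^1)$ that solve (1) weakly. By weak–strong uniqueness and parabolic smoothing, they are smooth.

### The spectrum of the wave

**Lemma 8.** Linearise (5) at the wave, in the frame in which the wave is steady. The only eigenvalue with $\operatorname{Re}z\ge0$ is $z=0$, and it is algebraically simple.

*Proof.* Eigenfunctions and generalised eigenfunctions are smooth. Every smooth symmetric perturbation is the first variation of (13) for a unique triple $(\delta s,\delta\vartheta,\delta Z)$. Indeed, applying $\Phi^*$ to its first magnetic harmonic gives $\sqrt{s_*}\,(\delta s/(2s_*)+i\,\delta\vartheta)$, and the remainder determines $\delta Z$.

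In these variables the linearised equations are those of (14):
$$(\partial_\tau+2\mu)\,\delta s=2s_*^2\,\mathsf c_R'(Z_*)\,\delta Z,\qquad \mathcal T(\partial_\tau)\,\delta Z=\partial_s\mathcal R\,\delta s+\partial_Z\mathcal R\,\delta Z,$$
while $\partial_\tau\delta\vartheta$ is a linear function of $(\delta s,\delta Z)$.

Suppose $(\delta s,\delta Z)$ is proportional to $e^{z\tau}$ with $\operatorname{Re}z\ge0$. The first equation gives $|\delta s|\le D\mu\|\delta Z\|$. By (15) and (16), the second gives
$$\|\delta Z\|\le D|\delta s|+D\mu^{2/3}\|\delta Z\|.$$
So $\delta s=0$ and $\delta Z=0$, and $\delta\vartheta$ is constant.

Thus the only eigenfunction is the phase shift, with $z=0$. A Jordan chain would give a solution with constant $(\delta s,\delta Z)$ and $\partial_\tau\delta\vartheta=1$, which we have just excluded. ∎

## 7. Proof of Theorem 1

Fix $L_0$ large enough for the preceding arguments, and then fix $\varepsilon_0$. From now on constants may depend on $L_0$, which itself depends only on $R_1,R_2,a_1,a_2$. In particular $\mu,\beta\asymp1$. Put $\Lambda=\mu\varepsilon/w^2\asymp\varepsilon^{1/3}$. By (17),
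$$s\asymp\min(1,e^{2\Lambda t}).$$

**(a)** We have $\|X\|_{\mathcal D}\le C\sqrt s$, so $\sup|b|\le C\sqrt s$. The weight in the norm of $\mathcal D$ gives $\|H\|_{L^1(dx\,d\phi)}\le C\sqrt s$, because $(1+|x|)^{-2/3}\in L^2(\mathbb R)$. By Cauchy–Schwarz, $\ell\|\partial\psi\|_{L^1}\le C\ell^{1/2}\sqrt s$. By (4) and interpolation,
$$\|b\|_{L^p(dx\,d\phi)}\le C\sqrt s\qquad(1\le p\le\infty).$$

For the lower bound, $|H_1|/\sqrt s=|g_L|+O(\eta+\mu^{2/3})\ge\frac12$ on $|x|\le1$, by our choice of $L_0$. So $\|b_\theta\|_{L^p(dx\,d\phi)}\ge c\sqrt s$.

Returning to the original variables multiplies these norms by a factor comparable to $\Gamma_0w^{1/p}\asymp\sqrt\nu\,\varepsilon^{1/(3p)}$. Finally, (12) gives
$$\|u-u_{TC}\|_{L^\infty}\le C(\varepsilon/w)\,\ell^{-1/2}s\le C\varepsilon^{1/2}s .$$

**(b)** Since $\omega(R_1)=0$, we have $\omega(r_0)=-\varepsilon w^{-2}Q(-L)$. The phase of the wave is therefore $\phi+\omega_*\tau=\varphi+\alpha t$, with
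$$\alpha=\varepsilon w^{-2}\big(Q(-L)+\omega_*\big)\asymp\varepsilon^{1/3}.$$
The two convergence estimates hold in $H^1$, by (13), (17), (19) and the smoothness of the wave. All the solutions involved are bounded in $H^1$ uniformly in time. Parabolic smoothing on unit time intervals then gives the estimates in every $C^j$.

**(c)** Fix $\varepsilon$ and $\nu$. System (1) is a semilinear parabolic equation on $\mathcal Z$, with smooth nonlinearity and compact resolvent. We use two standard results.

1. A periodic orbit is orbitally asymptotically stable, with asymptotic phase, if its Floquet multiplier $1$ is simple and all others lie inside the unit circle [H, §8.2].
2. A hyperbolic equilibrium has local stable and unstable manifolds, which are graphs tangent to the corresponding spectral subspaces. They contain all solutions that stay in a small ball for $t\ge0$, respectively for $t\le0$ [H, §5.2].

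Over one period the moving frame returns to its initial position. So the Floquet multipliers of the wave are obtained by exponentiating the eigenvalues in Lemma 8, and the first result applies. The wave is stable, and its basin of attraction $\mathcal U$ is open.

By Lemmas 4 and 5, $(u_{TC},0)$ is hyperbolic in $\mathcal Z$. Its unstable subspace is two-dimensional and purely magnetic, with coordinate $\Phi^*(X_1)\in\mathbb C$. On the connecting solution this coordinate equals $\sqrt s\,e^{i\vartheta}$. As $\tau$ ranges near $-\infty$ and we apply all shifts in $\phi$, it covers a punctured disc. So these solutions fill the punctured local unstable manifold, which is therefore contained in $\mathcal U$.

Suppose that some data tend to the equilibrium but lie neither on the local stable manifold nor in $\mathcal U$. Their solutions first leave a fixed small ball at times $T_j\to\infty$. Shift time by $T_j$. By parabolic compactness, a subsequence converges to a solution that stays in the closed ball for $t\le0$ and is on its boundary at $t=0$. This limit lies on the punctured unstable manifold, hence in the open set $\mathcal U$. So the data lie in $\mathcal U$ for large $j$, a contradiction.

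The stable manifold has codimension two. By tangency, it contains no small nonzero element of the unstable subspace, and these elements are purely magnetic. ∎

## 8. Two complements

**Proposition 9.** Let $\varepsilon\le\varepsilon_0$.

1. For every $\nu>0$ there is $\chi>0$ such that, for every $j$, there are data arbitrarily close to $(u_{TC},0)$ in $C^j$ whose solutions reach $\|B\|_{L^1}\ge\chi$.
2. Every eigenvalue $z$ of the induction operator of $u_{TC}$, with no symmetry imposed, satisfies $\operatorname{Re}z\le C\varepsilon^{1/3}$.

*Proof.* (1) The choice of $(m,k)$ and Lemma 4 do not involve $\nu$. So for every $\nu$, the spectral subspace of the linearisation for $\operatorname{Re}z>0$ contains a nonzero purely magnetic element. There is a local unstable manifold tangent to this subspace, consisting of solutions that converge exponentially to the equilibrium as $t\to-\infty$; this does not require hyperbolicity [Lu, §9.1]. By tangency, it contains a point with $B\ne0$. Let $\chi=\|B\|_{L^1}$ at that point, and take the data on its backward orbit.

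(2) It suffices to consider one Fourier mode $e^{i(m'\theta+k'z)}$ and an eigenvalue with real part $\lambda'>0$. The functions $\xi=rB_r$ and $\Gamma=rB_\theta$ cannot both vanish, since $B_z$ would then be a growing solution of an advection–diffusion equation. Test their equations with $\bar\xi/r$ and $\bar\Gamma/r$ and take real parts. This gives
$$(\lambda'+c\varepsilon m'^2)\|\xi\|\le C\varepsilon|m'|\,\|\Gamma\|,\qquad (\lambda'+c\varepsilon m'^2)\|\Gamma\|\le C(1+\varepsilon|m'|)\,\|\xi\|.$$
Hence
$$\lambda'\le C(\varepsilon|m'|)^{1/2}+C\varepsilon|m'|-c\varepsilon m'^2\le C\varepsilon^{1/3}.\qquad∎$$
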